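# Every braid type is realized in the planetary N-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the planar Newtonian $N$-body problem, $N\ge3$, with one sufficiently dominant mass and arbitrary fixed ratios between the other masses. We prove that every pure braid type is realized by infinitely many collision-free periodic solutions. The masses do not depend on the braid. For every $N$, this answers Montgomery's braid realization question affirmatively on an open set of masses.

## 1. Introduction

A collision-free periodic solution of the planar $N$-body problem determines a conjugacy class in the pure braid group $P_N$. Its *braid type* is its conjugacy class in $B_N/\langle\Delta^2\rangle$, where $\Delta^2$ is the full twist. Montgomery asks whether every pure braid type occurs [M2]; see also Moore [Mo]. Kajihara, Kin and Shibayama ask the same for pseudo-Anosov types [KKS1, Question 1.3].

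**Previous results.** For strong-force potentials, all tied braid types occur [M1]. For the Newtonian potential, the best results I know are these.

* For $N=3$ and equal or nearly equal masses, every type is realized by a solution that is periodic up to rotation (Moeckel–Montgomery [MM]).
* For $2a$ equal masses and $1\le p\le\lfloor a/2\rfloor$, a certain pseudo-Anosov type with stretch factor $(p+\sqrt{p^2+1})^{2a/\gcd(a,p)}$ is realized [KKS1].
* For $N$ equal masses, Yu's choreographies [Y] realize the types $(\sigma_1^{\pm1}\cdots\sigma_{N-1}^{\pm1})^N$ [KKS2].
* Certain cabled braids are realized near central configurations [FG].

For each $N$, the families in [KKS1, KKS2] are finite. The paper [KKS2] describes the question as wide open for $N\ge4$.

**Theorem 1.** *Let $N=n+1\ge3$ and $m_1,\dots,m_n>0$. There is $\mu_0>0$ such that the following holds for the planar Newtonian problem with masses $1,\mu m_1,\dots,\mu m_n$ whenever $0<\mu<\mu_0$.*

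*For every $b\in P_N$ and all but finitely many $K\in\mathbb Z$, there is a collision-free solution, periodic in the inertial frame, whose braid over one minimal period is conjugate in $P_N$ to $b\Delta^{2K}$.*

*The number $\mu_0$ can be chosen locally uniformly in $(m_1,\dots,m_n)$.*

Thus a single choice of masses realizes all pure braid types, including all pseudo-Anosov ones. In particular it realizes the braids of [KKS1] for every $p\ge1$. Non-pure braids can also be treated.

**Theorem 2.** *The number $\mu_0$ can be chosen so that the following also holds. Suppose the permutation $\varpi$ of $b\in B_N$ fixes the heavy body and satisfies $m_{\varpi(a)}=m_a$ for all $a$. Then there are $t_1>0$ and a collision-free solution with $\mathbf x_a(t+t_1)=\mathbf x_{\varpi(a)}(t)$ whose braid over $[0,t_1]$ has the type of $b$.*

The light bodies may have equal masses. The theorems do not cover the case in which all $N$ masses are equal.

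**Method.** The light bodies move near one slightly eccentric Kepler ellipse. When two of them meet, they undergo a long sequence of near-collisions. We design this sequence so that the pair twists a prescribed number of times, and so that its incoming and outgoing orbits satisfy a simple approximate linear relation. The resulting matching problem is uniformly solvable for all braid words.

These are second species solutions in Poincaré's sense. The idea of shadowing collision chains comes from [BM, BN, Bo], and the arcs in §4 are Hénon's generating arcs [H]. Lemma 3.1 expresses hyperbolicity in the manner of [AMB]. We prove all the shadowing statements we need.

**Notation.** Normalize $\sum m_a=1$, and call the light bodies *planets*. Their positions $q_a=\mathbf x_a-\mathbf x_0\in\mathbb C^*$ satisfy
$$\ddot q_a=-\frac{q_a}{|q_a|^3}+\mu\sum_{a'\ne a}m_{a'}\frac{q_{a'}-q_a}{|q_{a'}-q_a|^3}-\mu\sum_{a'}m_{a'}\frac{q_{a'}}{|q_{a'}|^3}.\tag{1}$$
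A periodic solution of (1) is periodic in the centre-of-mass frame. The energy and angular momentum, divided by $\mu$, are
$$\mathcal H_\mu=\sum m_a\Big(\frac{|\dot q_a|^2}2-\frac1{|q_a|}\Big)-\mu\sum_{a<a'}\frac{m_am_{a'}}{|q_a-q_{a'}|}+O(\mu),\qquad \mathcal C_\mu=\sum m_a\,q_a\wedge\dot q_a+O(\mu).$$
The $O(\mu)$ terms are polynomial in $(q,\dot q)$.

Let $\mathbf 1=(1,\dots,1)$ and $V=\mathbb R^n/\mathbb R\mathbf 1$. Identify $V$ with $\{\sum m_ax_a=0\}$, with inner product $\sum m_ax_ay_a$. Let $\mathbb T$ be $(\mathbb R/2\pi\mathbb Z)^n$ modulo common rotation.

## 2. A relay that generates all braids

Mark $n-1$ equally spaced sites on a circle. One planet rests at each site. The remaining planet $j$, the *runner*, moves counterclockwise with speed $1/m_j$. On reaching a resting planet $k$, it either *passes*, or *swaps*: $j$ stops and $k$ becomes the runner.

An *event* is this motion between two successive moments at which the runner is halfway between sites. There are finitely many events. For a given event we use the following notation.

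* $[x]=x_k-x_j$, and $\Pi$ is the orthogonal projection of $V$ onto $\{[x]=0\}$. It replaces $x_j,x_k$ by their weighted mean.
* $\lambda^0\in V$ is the vector of longitudes at the meeting, lifted so that $[\lambda^0]=0$.
* $v^{0-},v^{0+}\in V$ are the velocities before and after the meeting, and $d^-,d^+>0$ are the corresponding durations.

We have $\Pi v^{0-}=\Pi v^{0+}$ and $[v^{0-}]<0$. The number $[v^{0+}]$ is negative for a pass and positive for a swap.

Remove from $V$ all hyperplanes $\lambda_a-\lambda_{a'}\in2\pi\mathbb Z$ except $[\lambda]=0$. Let $\mathcal U$ be the component containing $\lambda^0$. It is convex and contains the whole event.

A *decorated event* is an event together with an integer *exponent* $\iota$, odd for a pass and even for a swap. A collision-free path $q(t)$ *follows* it if, for a continuous choice of $L=(\log q_a)_a$:

* $\operatorname{Im}L$ stays in $\mathcal U$;
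* a continuous argument of $[L]$ starts in $(0,\pi)$ and ends in $(\iota\pi,(\iota+1)\pi)$.

Let $\mathcal M$ be the space of collision-free configurations modulo translation and rotation, so that $\pi_1\mathcal M=P_N/\langle\Delta^2\rangle$. The set $\{\operatorname{Im}L\in\mathcal U,\ [L]\ne0\}$ is an open convex set minus a subspace of codimension two. The map $[L]$ is a homotopy equivalence from it to $\mathbb C^*$, and its subsets $\pm\operatorname{Im}[L]>0$ are convex. Hence *a cyclic sequence of decorated events determines the free homotopy class in $\mathcal M$ of every loop that follows it.*

Placing planet $a$ on the circle $|q_a|=a$, at its relay longitude, gives each event a *standard* exponent in $\{0,\pm1\}$.

In the *base state*, planet $a<n$ rests at site $a$, and planet $n$ runs through a fixed halfway point. For $\mathbf c\in\mathbb Z_{\ge1}^n$, define a closed relay $\mathcal S(\mathbf c)$, with standard exponents, as follows. Planet $n$ runs $c_n$ laps. During its first lap it swaps with each planet $a$, waits while $a$ runs $c_a$ laps, and swaps back. All other meetings are passes. Every pair of planets meets in $\mathcal S(\mathbf c)$.

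Our finitely many *letters* are:

* $\mathcal S(\mathbf 1)$ and $\mathcal S(\mathbf 1+\mathbf e_a)$, where $\mathbf e_1,\dots,\mathbf e_n$ is the standard basis;
* $\mathcal S(\mathbf 1)$ with any one exponent changed by $\pm2$;
* one *marker*, which is $\mathcal S(\mathbf 1)$ with one exponent raised by $6$.

**Lemma 2.1.** *The letters other than the marker generate $\pi_1\mathcal M$ as a semigroup. The letter $\mathcal S(\mathbf 1)$ is trivial.*

*Proof.* Motion on the concentric circles defines a homomorphism $\tau:\mathbb Z^n\to\pi_1\mathcal M$ with $\tau(\mathbf 1)=1$, and $\mathcal S(\mathbf c)$ represents $\tau(\mathbf c)$. Since $\tau(\mathbf e_a)^{-1}=\prod_{a'\ne a}\tau(\mathbf e_{a'})$, the semigroup contains $\tau(\mathbb Z^n)$.

Changing by $\pm2$ the exponent at a meeting of $j,k$ in $\mathcal S(\mathbf 1)$ gives elements $B_{jk}^{\pm1}$. To describe $B_{jk}$, move along the circles until $j$ and $k$ lie on a ray containing no other planet. Twist them fully along the segment joining them, and move back.

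The set of these aligned configurations is connected. Therefore $B_{jk}$ is conjugate, by an element of $\tau(\mathbb Z^n)$, to Artin's generator $A_{jk}$ [Bi]. Here base points are identified by a path along the circles. So the semigroup contains $A_{jk}^{\pm1}$ for $1\le j<k\le n$.

Finally, $\tau(\mathbf e_k)$ is a product of $A_{0k},\dots,A_{k-1,k}$, each occurring once. This gives the remaining generators $A_{0k}^{\pm1}$. ∎

## 3. The linear matching problem

For an event, let $\mathcal L$ be the space of $p=(\lambda,v^\pm,X^\pm,Y^\pm)\in V^7$ satisfying
$$[\lambda]=0,\qquad \Pi v^-=\Pi v^+,\qquad X^-=\Pi X^+,\qquad Y^+=\Pi Y^-.\tag{2}$$
Its dimension is $(n-2)+n+2(n-1)=\dim V^4$. Put
$$Z^\pm p=(\lambda\pm d^\pm v^\pm,\ v^\pm,\ X^\pm,\ Y^\pm)\in V^4.$$
Let $p^0\in\mathcal L$ have entries $\lambda^0$, $v^{0\pm}$ and $X^\pm=Y^\pm=0$. For consecutive events $h,h+1$ we have $Z^+p^0_h=Z^-p^0_{h+1}$, with the first entry read in $\mathbb T$.

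**Lemma 3.1.** *For every $W$ there is $C_0$ with the following property. Take a bi-infinite sequence of events such that every pair meets in any $W$ consecutive events. Then every bounded sequence $p_h\in\mathcal L_h$ satisfies*
$$\sup_h|p_h|\le C_0\sup_h|Z^+p_h-Z^-p_{h+1}|.$$

*Proof.* Suppose not. Normalize a sequence of counterexamples so that $\sup|p_h|=1$, shift so that $|p_0|\ge1/2$, and take a diagonal subsequence. This gives a sequence of events as in the statement and a nonzero bounded solution of $Z^+p_h=Z^-p_{h+1}$.

For this solution, $Y_h^+=\Pi_hY_{h-1}^+$ and $X_h^-=\Pi_hX^-_{h+1}$. A product of $W$ consecutive projections has norm less than $1$. Indeed, a vector whose norm it preserves is fixed by every factor, so all its coordinates agree. There are only finitely many such products, so boundedness forces $X=Y=0$.

The remaining entries describe a bounded, continuous, piecewise linear path $\lambda(s)$ in $V$. At a corner, $[\lambda]=0$ and the jump of $\lambda'$ is orthogonal to $\{[x]=0\}$. So $\langle\lambda,\lambda'\rangle$ is continuous, and its derivative between corners is $|\lambda'|^2$.

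Thus $|\lambda|^2$ is convex and bounded on $\mathbb R$, which gives $\lambda'=0$. Since every pair meets, $\lambda=0$. This is a contradiction. ∎

Apply the lemma to periodic sequences and count dimensions. For every cyclic word in the letters, the operator
$$\mathcal A:(p_h)\longmapsto(Z^+p_h-Z^-p_{h+1})$$
is invertible, and $\|\mathcal A^{-1}\|\le C_0$ in the supremum norm. The constant does not depend on the word.

## 4. Return arcs in the Kepler problem

For $\ddot q=-q/|q|^3$, near the counterclockwise unit circular orbit, we use three elements as coordinates: the mean motion $\nu$, the mean longitude $\Lambda$, and the eccentricity vector
$$E=Q(q,\dot q)-q/|q|,\qquad Q(q,U)=-\mathrm i\,(q\wedge U)\,U.$$
For small real $\varepsilon$, let $c_\varepsilon(t)$ be the orbit with $(\nu,E,\Lambda)=(1,\varepsilon,t)$. A *Jacobi field* is a solution of the linearized equation along $c_\varepsilon$. The Wronskian $\langle\dot\xi,\xi_1\rangle-\langle\xi,\dot\xi_1\rangle$ of two Jacobi fields is constant.

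Along $c_0$, write Jacobi fields as $e^{\mathrm it}z$ with $z=x+\mathrm iy$. If $v,\zeta$ are the variations of $\nu,E$, then
$$x=-\tfrac23v-\operatorname{Re}\zeta\cos t-\operatorname{Im}\zeta\sin t,\qquad y=y_0+vt+2\operatorname{Re}\zeta\sin t-2\operatorname{Im}\zeta\cos t.$$
This family of curves $z$ is invariant under time translation. Define
$$X+\mathrm iY=\zeta+\tfrac23(1+\mathrm i)v,\tag{3}$$
so that $x(0)=-X$ and $x(\pi/2)=-Y$. Then
$$\begin{aligned}z(0)=0&\ \Longrightarrow\ X=0,\quad \dot z(0)=\tfrac23v-Y-\tfrac{\mathrm i}3v,\\ z(\tfrac\pi2)=0&\ \Longrightarrow\ Y=0,\quad \dot z(\tfrac\pi2)=X-\tfrac23v-\tfrac{\mathrm i}3v.\end{aligned}\tag{4}$$

### The model curves

**The loop $\Gamma_0$** is $z=\sin t+2\mathrm i(\cos t-1)$ for $0\le t\le\omega_0:=2\pi$. Its initial and final velocities are $1$. Its argument changes by $-\pi$.

**The arcs $\Gamma_1,\Gamma_2$.** For $\alpha=1,2$, let $s=s_\alpha\in(\alpha\pi,\alpha\pi+\pi/2)$ solve $\tan s=3s/4$, and put $\omega_\alpha=2s_\alpha$. The arc $\Gamma_\alpha$ is
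$$x=\cos t-\cos s,\qquad y=\tfrac32t\cos s-2\sin t=2t\Big(\frac{\sin s}s-\frac{\sin t}t\Big),\qquad |t|\le s.$$
It vanishes only at its ends: $x=0$ implies $|\sin t|=|\sin s|\ne0$, and then $y=0$ implies $|t|=s$. Its initial and final velocities are
$$\sin s-\tfrac{\mathrm i}2\cos s,\qquad -\sin s-\tfrac{\mathrm i}2\cos s.\tag{5}$$
Their slopes are $-2/(3s)$ and $2/(3s)$.

Put $\gamma=\arctan(2/(3s_1))$. The initial and final velocities of $\Gamma_1$ have arguments $\pi-\gamma$ and $\gamma$. Since $\tan s_1<s_1$, the function $\sin t/t$ decreases on $(0,s_1]$. Hence $y$ has the sign of $-t$ in the interior of $\Gamma_1$, while $x(0)>0$. The argument of $\Gamma_1$ therefore changes by $-2\pi+2\gamma$.

The number $s_1/\pi$ is irrational. Otherwise $s_1=\frac43\tan s_1$ would be algebraic, contradicting the transcendence of $\pi$.

**Entry and exit.** The fields with $X=Y=0$ and $v=-3/2$ are
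$$x=1-\cos t-\sin t,\qquad y=y_0-\tfrac32t+2\sin t-2\cos t.$$
The zeros of $x$ are $2\pi l$ and $2\pi l+\pi/2$ for $l\in\mathbb Z$. There $y-y_0$ equals $-3\pi l-2$ and $-3\pi l-3\pi/4+2$, respectively. These values are all distinct, so such a field has at most one zero.

Let $\Gamma_{\rm in}$ be the field vanishing at $0$, restricted to $t\le0$. Let $\Gamma_{\rm out}$ be the field vanishing at $\pi/2$, restricted to $t\ge\pi/2$. Their velocities at these zeros have slopes $-1/2$ and $1/2$.

### Continuation

**Lemma 4.1.** *Let two non-interacting planets start at the same point with small relative speed $\rho$, their centre of mass having a state close to the unit circular orbit. For each of $\pm\Gamma_0,\pm\Gamma_1,\pm\Gamma_2$, there are a direction of relative velocity and a duration, close to those of that arc, for which the planets collide again. They form a nondegenerate solution of the collision equation, and depend analytically on the data, including at $\rho=0$.*

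*Proof.* The relative position divided by $\rho$ extends analytically to $\rho=0$, where it is a Jacobi field $\xi$. We apply the implicit function theorem to its final value, at the circular orbit.

The derivative with respect to the duration is $\dot\xi\ne0$. The derivative with respect to the direction is the final value of an independent Jacobi field $\xi_1$ that vanishes initially. By the Wronskian identity, this value is orthogonal to $\dot\xi$. It is nonzero provided that some field vanishing initially does not vanish finally.

For the durations $\omega_1,\omega_2$, the periodic field $\Gamma_0$ is such a field. For the duration $2\pi$, take $z(0)=0$ and $\dot z(0)=\mathrm i$, which gives $z(2\pi)=-6\pi\mathrm i$. ∎

At $\rho=0$ we obtain Jacobi fields along $c_\varepsilon$ that start at any time $t$ and vanish again at a time $t'=g_\varepsilon(t)$. Let $U,U'$ be their initial and final velocities, and put
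$$\Delta Q=Q(c_\varepsilon(t'),U')-Q(c_\varepsilon(t),U).$$
Set $\kappa_0=0$ and $\kappa_\alpha=4/(4+9s_\alpha^2)$ for $\alpha=1,2$.

**Lemma 4.2.** *For the arcs $\pm\Gamma_\alpha$, put $D=\kappa_\alpha(e^{\mathrm i(t+\omega_\alpha)}-e^{\mathrm it})$. Uniformly in $t$,*
$$t'=t+\omega_\alpha+2\varepsilon\operatorname{Im}D+O(\varepsilon^2),\qquad \frac{|U'|}{|U|}=1-\varepsilon\operatorname{Re}D+O(\varepsilon^2),$$
$$\Delta Q=-|U|^2\big(D+O(\varepsilon)\big).$$

*Proof.* For $\varepsilon=0$, at a zero of $z$ we have $Q=\dot y(\dot y-\mathrm i\dot x)e^{\mathrm it}$. This gives $\Delta Q=0$ for $\Gamma_0$. For the other arcs, (5) gives
$$\Delta Q=-\tfrac{\mathrm i}2\cos^2s\,\sin s\;e^{\mathrm i(t+s)}=-\tfrac14\cos^2s\,\big(e^{\mathrm i(t+2s)}-e^{\mathrm it}\big).$$
Since $|U|^2=\sin^2s+\frac14\cos^2s$, the third formula follows.

The Kepler energy $H$ and angular momentum $G$ satisfy $|E|^2=1+2HG^2$. Evaluate this identity at $(c_\varepsilon,\dot c_\varepsilon+\sigma U)$ and compare coefficients of $\sigma^2$. Writing $H_1,G_1,E_1$ for the first variations, we get
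$$G^2|U|^2-2\varepsilon\operatorname{Re}Q(c_\varepsilon,U)=|E_1|^2-4GH_1G_1-2HG_1^2.$$
The right side is the same at both zeros, because first variations of integrals are constant along a Jacobi field. Hence
$$(1-\varepsilon^2)(|U'|^2-|U|^2)=2\varepsilon\operatorname{Re}\Delta Q,$$
which gives the second formula.

Next, differentiate the family of fields with respect to the starting time $t$. The result is a Jacobi field with values $-U$ at $t$ and $-g_\varepsilon'(t)U'$ at $t'$. The Wronskian identity gives
$$g_\varepsilon'(t)=|U|^2/|U'|^2=1+2\varepsilon\operatorname{Re}D+O(\varepsilon^2).$$
Integration yields the first formula up to a term $C\varepsilon$ with $C$ constant. Finally, $c_{-\varepsilon}(t+\pi)=-c_\varepsilon(t)$ implies $g_{-\varepsilon}(t+\pi)=g_\varepsilon(t)+\pi$. So $C=0$. ∎

## 5. The sequence of arcs for one event

At a junction of two arcs, suppose the relative velocity turns by an angle $\chi$ with $0<|\chi|<\pi$. We assign to the argument of the relative position the jump
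$$\chi+\pi\operatorname{sgn}\chi.\tag{6}$$
This is the angle swept by an attracting Kepler hyperbola with deflection $\chi$. The slopes computed in §4 show that $0<|\chi|<\pi$ at every junction used below.

Let $F$ be a large constant, fixed in Lemma 5.1. Let $\eta>0$ and $\ell\in\mathbb N$. Since $\omega_1/2\pi$ is irrational, we can successively choose integers $f_0,\dots,f_{\ell+1}\in[F,F']$ such that, modulo $2\pi$ and with errors at most $\eta$,
$$f_0\omega_1+\sum_{l'=1}^{l}(\omega_2+f_{l'}\omega_1)\equiv\frac\pi2-s_2\quad(0\le l\le\ell),\qquad f_{\ell+1}\omega_1\equiv s_2+\pi.\tag{7}$$
Here $F'$ depends only on $F$ and $\eta$. Consider the sequence of arcs, read from left to right,
$$\Gamma_{\rm in}\ \Gamma_1^{f_0}\ (\Gamma_2\Gamma_1^{f_1})\cdots(\Gamma_2\Gamma_1^{f_\ell})\ \Gamma_1^{f_{\ell+1}}\ \Gamma_{\rm out}.\tag{8}$$
Call each bracket a *round*. With rule (6), the argument runs from $\pi/2$ at $t=-\infty$ to $\pi/2+\iota\pi$ at $t=+\infty$, for some integer $\iota$. We call $\iota$ the exponent of the sequence.

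**Lemma 5.1.** *There is $F$, independent of $\eta$ and $\ell$, such that every exponent $|\iota|\le7$ can be obtained from (8) by changing signs of arcs and inserting single loops $\pm\Gamma_0$ between consecutive copies of $\pm\Gamma_1$. The last arc is then $\Gamma_{\rm out}$ for odd $\iota$, and $-\Gamma_{\rm out}$ for even $\iota$.*

*Proof.* We compute the change of argument from the start of $\Gamma_1$ to the start of the next copy of $\pm\Gamma_1$.

| Arcs | Deflections | Change of argument |
|---|---|---|
| $\Gamma_1,\ \Gamma_1$ | $\pi-2\gamma$ | $(-2\pi+2\gamma)+(2\pi-2\gamma)=0$ |
| $\Gamma_1,\ -\Gamma_1$ | $-2\gamma$ | $(-2\pi+2\gamma)+(-\pi-2\gamma)=-3\pi$ |
| $\Gamma_1,\ -\Gamma_0,\ -\Gamma_1$ | $\pi-\gamma$, twice | $(-2\pi+2\gamma)+2(2\pi-\gamma)-\pi=\pi$ |

By the first row, the exponent of (8) has absolute value at most $C(\ell+1)$, with $C$ absolute. There are at least $(F-1)(\ell+2)$ junctions of the first kind.

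Replace one of them by the second or third kind, and negate all later arcs. This changes the exponent by $-3$ or $+1$. Any total change $d$ needs at most $|d|+2$ replacements, so a large fixed $F$ suffices.

The last assertion holds because $y\to-\infty$ on $\Gamma_{\rm out}$. ∎

For each decorated event with $|\iota|\le7$, fix such a modified sequence. Its exit sign agrees with the event, since the variation $v$ is negative on $\Gamma_{\rm out}$ and positive on $-\Gamma_{\rm out}$.

Put $\kappa=(\kappa_1-\kappa_2)\sin s_2>0$. For $T_0\ge1$, $T\in[T_0,2T_0]$ and $\rho_\pm$ in a fixed compact subset of $(0,\infty)$, set
$$\varepsilon=\frac T{2\kappa\ell},\qquad w(\sigma)=\rho_+e^{\sigma-T}+\mathrm i\rho_-e^{-\sigma},\qquad t_*=2\arg w(0)-\pi.\tag{9}$$

**Lemma 5.2.** *Follow the finite arcs of the modified sequence as Jacobi fields along $c_\varepsilon$. Start at time $t_*$ with speed $|w(0)|$, and preserve the speed at junctions. Then the final speed is $|w(T)|+o(1)$, the final time is $\frac\pi2+2\arg w(T)+o(1)$ modulo $2\pi$, and*
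$$\operatorname{Im}\sum_{\rm arcs}\Delta Q=\ell\big(4\kappa\rho_-\rho_+e^{-T}+o(1)\big).$$
*For fixed $T_0$, the terms $o(1)$ are uniformly as small as desired if first $\eta$ is taken small and then $\ell$ large.*

*Proof.* For $0\le l\le\ell$, let $t_l$ and $\rho_l$ be the time and speed after the initial $f_0$ copies of $\pm\Gamma_1$ and $l$ rounds. Let $\Omega_l$ be the sum of the numbers $\omega_\alpha$ over all arcs used so far. Put
$$\varphi_l=t_l-\Omega_l+\pi,\qquad w_l=\rho_le^{\mathrm i\varphi_l/2}.$$
Then $w_0=w(0)+o(1)$. By (7), $\varphi_l\equiv t_l+s_2+\pi/2+O(\eta)$.

A round has $O_\eta(1)$ arcs. Signs and loops do not affect the sum of the quantities $D$ to leading order, and the terms from $\Gamma_1$ telescope. By (7), the sum over round $l+1$ is
$$(\kappa_2-\kappa_1)\big(e^{\mathrm i(t_l+\omega_2)}-e^{\mathrm it_l}\big)+O(\eta)+O_\eta(\varepsilon)=-2\kappa e^{\mathrm i\varphi_l}+O(\eta)+O_\eta(\varepsilon).$$
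By Lemma 4.2, each arc multiplies $\rho e^{\mathrm i\varphi/2}$ by $1-\varepsilon\overline D+O(\varepsilon^2)$. Hence
$$w_{l+1}=w_l+2\kappa\varepsilon\,\overline{w_l}+\varepsilon|w_l|\big(O(\eta)+O_\eta(\varepsilon)\big).$$
This is a perturbed Euler scheme with step $T/\ell$ for the equation $w'=\overline w$, which the function in (9) solves. Gronwall's inequality gives $w_l=w(lT/\ell)+o(1)$. The statements about final speed and time now follow from the last condition in (7).

By Lemma 4.2, round $l+1$ contributes $2\kappa w_l^2+o(1)$ to $\sum\Delta Q$. The arcs outside the rounds contribute $O_\eta(1)$. Since $\operatorname{Im}w(\sigma)^2=2\rho_-\rho_+e^{-T}$ for every $\sigma$, the last formula follows. ∎

Up to errors $O(e^{-T_0})+o(1)$, the sequence therefore starts at phase $0$ with speed $\rho_-$ and ends at phase $\pi/2$ with speed $\rho_+$. The two speeds can be prescribed independently.

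## 6. Resolving one collision

**Lemma 6.1.** *Consider a motion of non-interacting Kepler planets on a compact time interval. Suppose its only collision is between $j$ and $k$, at an interior time $0$. Suppose that only their relative velocity jumps there, from $U^-\ne0$ to $U^+=e^{\mathrm i\chi}U^-$, with $0<|\chi|<\pi$.*

*For small $\mu>0$ there is a collision-free solution of (1), depending continuously on these data, such that as $\mu\to0$:*

1. *positions converge uniformly to those of the given motion, and velocities converge uniformly away from $t=0$;*
2. *$(\mathcal H_\mu,\mathcal C_\mu)$ converges to the value of $(\mathcal H_0,\mathcal C_0)$ on the given motion;*
3. *the change of $\arg(q_k-q_j)$ converges to that of the given motion, computed with rule (6).*

*The convergence is uniform on compact sets of data.*

*Proof.* Let $R(s)$ be the hyperbolic solution of $R''=-(m_j+m_k)R/|R|^3$ with asymptotic velocities $U^\pm$ and pericentre at $s=0$. It is unique and depends continuously on $U^\pm$.

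Put $\varrho=q_k-q_j$, and prescribe $\varrho(0)=\mu R(0)$ and $\dot\varrho(0)=R'(0)$. Keep the given states of the pair's centre of mass and of the other planets. Assertion 2 follows from
$$\tfrac12|R'(0)|^2-(m_j+m_k)/|R(0)|=\tfrac12|U^\pm|^2.$$

Near the collision configuration, all accelerations except the pair's mutual attraction are bounded. Hence, for fixed $S$, $\varrho(\mu s)/\mu\to R(s)$ in $C^1[-S,S]$. For large $S$, both $R(S)/S$ and $R'(S)$ are close to $U^+$.

Let $t\ge\mu S$. As long as $\dot\varrho$ stays within $|U^+|/2$ of $U^+$, so does $\varrho/t$. During this time the mutual attraction has integral
$$O\Big(\int_{\mu S}^\infty\mu t^{-2}\,dt\Big)=O(1/S).$$
The assumed bound therefore persists up to a small time $t_0$ independent of $\mu$. In fact $\dot\varrho$ and $\varrho/t$ stay arbitrarily close to $U^+$ on $[\mu S,t_0]$ if $S$ is large and $t_0$ is small. In particular there is no collision.

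On this interval, each planet obeys the Kepler equation with a forcing term of $L^1$ norm $O(1/S)+O(\mu)$. Apply Gronwall's inequality, and let first $\mu\to0$ and then $S\to\infty$. This proves assertion 1 up to time $t_0$. Beyond $t_0$ the perturbation is regular. Negative times are treated in the same way.

The hyperbola sweeps the angle (6), and $\varrho$ stays in narrow cones for $\mu S\le|t|\le t_0$. This proves assertion 3. ∎

## 7. Orbit segments realizing an event

For a state of all the planets, use the osculating Kepler elements. Put $\hat\nu=\sum m_a\nu_a$ and $\hat E=\sum m_aE_a$. If $\hat E\ne0$, rotate the state so that $\hat E>0$. Given a scale $\delta>0$, its *reduced coordinates* are $(\lambda,v,X,Y)\in\mathbb T\times V^3$, where
$$\lambda=(\Lambda_a)_a,\qquad v_a=\frac{\nu_a-\hat\nu}\delta,\qquad \zeta_a=\frac{E_a-\hat E}\delta,$$
and $X,Y$ are defined by (3). When a runner $a$ is specified, the *section* is given by $\Lambda_a-\arg\hat E\in2\pi\mathbb Z$.

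A *broken solution* is a finite sequence of collision-free solutions of (1) on consecutive time intervals, with jumps allowed between them.

**Proposition 7.1.** *Let $r>0$ be sufficiently small, and let $0<\beta\le r$. There are $T_0,\ell,\delta,\theta_0,\mu_0>0$ such that the following holds for every $\mu\in(0,\mu_0)$ and every decorated event with $|\iota|\le7$.*

*There are a closed Euclidean ball $\mathcal B$ centred at $0$ and a continuous family of broken solutions, parametrized by*
$$p\in\mathcal L,\quad |p-p^0|\le r,\qquad T\in[T_0,2T_0],\qquad \psi\in\mathcal B,$$
*with the following properties, where $\varepsilon=T/(2\kappa\ell)$.*

**(a)** *There is a continuous function $\Psi(p,T,\psi)$ with $\psi-\Psi\in\mathcal B$. If $\Psi=0$, the broken solution is a true solution, follows the decorated event, and has*
$$(\mathcal H_\mu,\mathcal C_\mu)=\big(-\tfrac12,\sqrt{1-\varepsilon^2}\big).\tag{10}$$

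**(b)** *Its initial and final states lie on the sections of the initial and final runners. Their reduced coordinates are within $\beta$ of $Z^-p$ and $Z^+p$, respectively.*

**(c)** *The small angle $\theta=\arg(\hat E_{\rm final}/\hat E_{\rm initial})$ satisfies $\theta\le-2\theta_0$ when $T=T_0$, and $\theta\ge-\theta_0$ when $T=2T_0$.*

**(d)** *Two such endpoint states with the same $T$, runner and reduced coordinates, both satisfying (10), differ by a rotation.*

*Proof.* We choose the parameters in the order
$$T_0\text{ large},\quad \eta\text{ small},\quad \ell\text{ large},\quad \delta\text{ small},\quad \mathcal B\text{ small},\quad \mu_0\text{ small}.$$
There are finitely many decorated events and the parameter sets are compact, so all choices can be made uniformly. In Steps 1–4 we take $\mu=0$.

**Step 1: a collision chain.** Given $p$, define $\zeta^\pm$ by (3). Following (4), put
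$$u^-=\tfrac23[v^-]-[Y^-]-\tfrac{\mathrm i}3[v^-],\qquad u^+=[X^+]-\tfrac23[v^+]-\tfrac{\mathrm i}3[v^+],\qquad \rho_\pm=|u^\pm|.$$
For small $r$, the numbers $\rho_\pm$ are bounded away from zero. Define $w$ and $t_*$ by (9).

At time $t_*$, give planet $a$ the elements
$$\nu_a=\nu_*+\delta(\Pi v^-)_a,\qquad E_a=E_*+\delta(\Pi\zeta^-)_a,\qquad \Lambda_a=t_*+\lambda_a-\lambda_j.$$
Planets $j,k$ then have the same position $q$ and the same velocity. Keeping their centre-of-mass velocity, give them the incoming relative velocity
$$\delta\,|w(0)|\,\frac{u^-}{|u^-|}\,\frac q{|q|}.$$

Choose the real numbers $\nu_*,E_*$ so that (10) holds with $\mu=0$. At $\delta=0$, the two integrals are
$$\Big(-\tfrac12\nu_*^{2/3},\ \nu_*^{-1/3}\sqrt{1-E_*^2}\Big).\tag{11}$$
This map is an embedding for $\nu_*>0$ and $0<E_*<1$. The implicit function theorem therefore gives $(\nu_*,E_*)=(1,\varepsilon)+O(\delta)$.

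Using Lemma 4.1, let the pair follow the finite arcs of the modified sequence (8). At each collision, change only the direction of the relative velocity. After the last collision, choose the direction of $u^+q/|q|$, where $q$ is now the last collision point. These changes preserve $\mathcal H_0$ and $\mathcal C_0$.

Continue backward from the first collision for a time $d^-/\delta+O(1)$, and forward from the last for a time $d^+/\delta+O(1)$, stopping on the sections. To make the stopping times continuous in the parameters, prescribe fixed values in $2\pi\mathbb Z$ for the lifted section angles. These angles increase at rate $1+O(\delta)$.

**Step 2: the endpoints.** Let $\delta\to0$. Between the first and last collisions, the pair's centre of mass converges to $c_\varepsilon$. Its relative position divided by $\delta$ converges to the chain of Lemma 5.2. During this time $\lambda$ changes by $O(\delta)$.

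Each collision preserves momentum. It therefore changes the pair's weighted sum of any smooth function of $(q,\dot q)$ by $O(\delta^2)$. Hence $\hat E\to\varepsilon$, and $\Pi v$ and $\Pi\zeta$ are conserved in the limit. This agrees with (2), which gives $\Pi v^+=\Pi v^-$ and $\Pi\zeta^+=\Pi\zeta^-$.

Before the first collision and after the last, $([v],[\zeta])$ converges to the variation of the elements along the entry or exit Jacobi field. By Lemma 5.2 and (4), these limits equal $([v^-],[\zeta^-])$ and $([v^+],[\zeta^+])$, up to $O(e^{-T_0})+o(1)$.

A vector $x\in V$ is determined by $\Pi x$ and $[x]$, and $\dot\lambda=\delta v$ during free motion. So (b) holds with error at most $\beta/2$.

**Step 3: the winding.** A planet's polar angle is a smooth function of $(\Lambda,E)$ and equals $\Lambda$ when $E=0$. Thus $\operatorname{Im}L$ stays within $O(r)$ of the relay path, and hence in $\mathcal U$. In particular, only $j$ and $k$ can collide. It remains to follow $[L]=\log(q_k/q_j)$.

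Before the first collision, $[\nu]/\delta$ is close to $[v^{0-}]<0$ and $[E]=O(\delta)$. At that collision, $[\Lambda]=O(\delta)$. The constants here depend only on the masses. So there is $R_0$, depending only on the masses, such that $\operatorname{Im}[L]>0$ at all times more than $R_0$ before the first collision. Likewise, $\operatorname{Im}[L]$ has the sign of $[v^{0+}]$ at all times more than $R_0$ after the last collision.

Now consider the remaining bounded parts of the entry and exit, and each finite arc. On each of them, after an affine change of time, a positive multiple of $[L]$ is $C^1$-close to the corresponding model curve. With our parameter choices the error is $O(r)$, regardless of the number of arcs.

The model curves have simple zeros at their collision ends and no other zeros. For small $r$ there are therefore no extra collisions, and all arguments and deflections are close to those of the model.

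These errors do not accumulate. If the lifted arguments are close at the end of one arc, continuity of (6) shows that they differ by less than $\pi$ at the start of the next. They are also close modulo $2\pi$ there, so they are close again. The chain thus has the exponent prescribed in Lemma 5.1.

**Step 4: the rotation.** Put $m_{jk}=m_jm_k/(m_j+m_k)$. Since $Q$ is quadratic in the velocity, a collision with relative velocities $U^\pm$ changes $\hat E$ by exactly
$$m_{jk}\big(Q(q,U^+)-Q(q,U^-)\big).$$
Between collisions $\hat E$ is constant. Summing over the collisions gives
$$\lim_{\delta\to0}\frac{\hat E_{\rm final}-\hat E_{\rm initial}}{\delta^2}=m_{jk}\Big(Q_{\rm out}-Q_{\rm in}-\sum_{\rm arcs}\Delta Q\Big).$$
The terms $Q_{\rm in},Q_{\rm out}$ come from the entry and exit, and are bounded independently of $\ell$. Divide by $\lim\hat E=\varepsilon=T/(2\kappa\ell)$ and use Lemma 5.2:
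$$\theta=-8\kappa^2\delta^2\ell^2\Big(m_{jk}\rho_-\rho_+\frac{e^{-T}}T+o(1)\Big).$$
Here $o(1)$ is made small by the choices of $\eta,\ell,\delta$, after $T_0$ is fixed.

The factors $m_{jk}\rho_-\rho_+$ lie in a fixed compact subset of $(0,\infty)$. Choose $T_0$ so that the smallest main term in the bracket at $T=T_0$ exceeds three times the largest at $T=2T_0$. Then (c) holds with strict inequalities and a common $\theta_0=O(\delta^2)$.

**Step 5: positive masses.** We first introduce artificial defects $\psi=(\psi_0,\psi_1,\dots)$ into the chain.

* In Step 1, add $\psi_0\in\mathbb R^2$ to the right side of (10).
* On the $l$-th finite arc, one time unit after its start, add $\psi_l\in\mathbb R^{4n}$ to the state.

The collision equations are nondegenerate by Lemma 4.1. For $\psi$ in a small ball $\mathcal B$, we can therefore solve them again, one after another. This gives a continuous family of chains with prescribed jumps, and the preceding conclusions persist.

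Cut each chain at the jump times. Every piece contains exactly one collision. Replace it by the solution of Lemma 6.1, and adjust the two outer ends to lie on the transverse sections.

Let $\Psi_0$ be the error in (10) on the first piece, and let $\Psi_l$ be the jump between the new pieces at the $l$-th cut. As $\mu\to0$, we have $\Psi\to\psi$ uniformly. Hence $\psi-\Psi\in\mathcal B$ for small $\mu$.

If $\Psi=0$, the pieces form one collision-free solution satisfying (10). Near a collision, $[L]$ is asymptotic to $(q_k-q_j)/q_j$. So Step 3 and Lemma 6.1(3) show that this solution follows the decorated event. This proves (a). Properties (b) and (c) persist by uniform convergence.

For (d), note that all endpoint states have $(\hat\nu,|\hat E|)$ in the square of side $\varepsilon$ centred at $(1,\varepsilon)$. Up to rotation, a state on the section is determined by this pair and its reduced coordinates.

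Fix the reduced coordinates. The planets are uniformly separated at these endpoints. Hence $(\mathcal H_\mu,\mathcal C_\mu)$, as a function on the square, converges in $C^1$ to the embedding (11) as $\delta,\mu\to0$. It is therefore injective for small $\delta$ and $\mu$. ∎

## 8. Proofs of the theorems

### Proof of Theorem 1

Take $C_0\ge1$ from §3, and apply Proposition 7.1 with $\beta=r/(2C_0)$. This fixes $\mu_0$ before any braid is chosen. Let $0<\mu<\mu_0$.

Given $b$, Lemma 2.1 provides a word representing its class in $\pi_1\mathcal M$ and containing the marker exactly once. Append copies of the trivial letter $\mathcal S(\mathbf 1)$ until the number $M$ of events satisfies $M\theta_0>2\pi$. Put $J=\lfloor M\theta_0/2\pi\rfloor+1$, so that
$$M\theta_0<2\pi J<2M\theta_0.\tag{12}$$

**Closing the orbit.** For each event $h\in\mathbb Z/M$, take the broken solution with parameters $(p_h,T,\psi_h)$. The parameter $T$ is common to all events.

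Let $\Phi_h\in V^4$ be the final reduced coordinates of segment $h$ minus the initial reduced coordinates of segment $h+1$. In $\mathbb T$ we take the small difference. By (b),
$$\|\Phi-\mathcal A(p-p^0)\|\le2\beta.$$
Put $\Theta=2\pi J+\sum_h\theta_h$. By (c) and (12), $\Theta<0$ when $T=T_0$, and $\Theta>0$ when $T=2T_0$.

Let $\operatorname{pr}$ be the nearest-point projection of $\mathbb R$ onto $[T_0,2T_0]$. Consider the continuous map
$$(p,T,\psi)\longmapsto\big(p-\mathcal A^{-1}\Phi,\ \operatorname{pr}(T-\Theta),\ \psi-\Psi\big).$$
It maps the compact convex parameter set into itself, by (a) and the estimate
$$\|p-\mathcal A^{-1}\Phi-p^0\|\le2C_0\beta=r.$$
Brouwer's theorem gives a fixed point. There $\Phi=0$ and $\Psi=0$. The signs of $\Theta$ exclude $T=T_0$ and $T=2T_0$, so also $\Theta=0$.

By (a), all segments are true solutions with the same integrals. By (d), they can be rotated so that they join. The final state of the resulting solution is its initial state rotated by $\sum\theta_h=-2\pi J$. The solution is therefore periodic.

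It is collision-free and follows the chosen decorated events. By §2, its braid is conjugate in $P_N$ to $b\Delta^{2K}$ for some $K$.

**The period is minimal.** Consider the maximal time intervals on which the angular distance between some two planets is less than $\pi/(2(n-1))$. By Step 3, each segment contains exactly one such interval during which two polar angles coincide. The exponent of the event is determined by the motion on that interval.

The cyclic list of exponents is thus intrinsic to the solution. Exactly one of them, in the marker, exceeds $3$. Hence there is no shorter period.

**The values of $K$.** The integer $K$ differs from the winding number of $q_n$ by a constant depending only on $b$. That winding number is $-J$ plus a sum of integers, one per segment, which count the turns of $q_n$ between the two sections. Each of these integers equals that of the collision chain, so it is constant on the connected parameter set. It is positive and of order $1/\delta$.

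In Step 1, we may end any segment one revolution later without affecting the estimates. Choose the constants in Proposition 7.1 to allow both versions. A word with $M$ events then yields $M+1$ consecutive values of $K$.

Appending $\mathcal S(\mathbf 1)$ changes the least of these values by a bounded amount. Under repeated appending, both this least value and $M$ tend to infinity. So all sufficiently large $K$ occur. Applying this to the mirror image of $b$, and reflecting the solutions, gives all sufficiently negative $K$.

**Uniformity in the masses.** Equation (1) enters only through Lemma 6.1 and Step 5. Keep the collision chains and coordinates built from $m$, but use nearby normalized masses $m'$ in (1). All the convergence statements used there remain valid as $(\mu,m')\to(0,m)$. Hence one $\mu_0$ works on a neighbourhood of $m$. ∎

### Proof of Theorem 2

A swap transposes the runner with the occupant of a site, and these transpositions generate the symmetric group. For each mass-preserving permutation $\varpi$, fix a relay with standard exponents from the base state to the base state relabelled by $\varpi$.

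Every braid with permutation $\varpi$ is a pure braid followed by this relay, modulo full twists. By Lemma 2.1, its type is represented by an arbitrarily long word in the letters followed by this relay.

Relabelling by $\varpi$ is an isometry of $V$ and a symmetry of (1), and it respects the reduced coordinates and the sections. Use it in the last matching equation. Repeating the word with successive relabellings gives a bi-infinite sequence to which Lemma 3.1 applies, with $W$ independent of the braid.

The twisted operator $\mathcal A$ therefore has a uniformly bounded inverse. After enlarging $C_0$ at the outset, the same fixed-point argument gives a solution with $q_a(t+t_1)=q_{\varpi(a)}(t)$ and the required braid type. ∎
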